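\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\e{{\rm e}}
\def\d{{\rm d}}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\M{{\mathsf M}}
\def\N{{\mathsf N}}
\def\E{{\mathsf E}}
\def\one{{\mathbf 1}}
\def\dist{{\rm dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{proposition}{section}
\numberwithin{equation}{section}

\title[Endpoint bounds in lacunary directions]{Endpoint bounds for maximal operators in lacunary directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nagel, Stein and Wainger proved that maximal averages in a lacunary set of directions are bounded on $L^p$ for $p>1$. We find the endpoint of this theorem. In the plane, the maximal operator over rectangles whose directions form a lacunary set of order $D$ is of weak type $L(\log L)^{D+1}$, and this Orlicz class is optimal. In $\R^n$, the operator of Nagel, Stein and Wainger is of weak type $L(\log L)^2$, whatever the dimension. These exponents cannot be lowered even for averages over segments. We also obtain the sharp growth of the planar $L^p$ norms as $p\to1$. The proof uses a separate Calder\'on-Zygmund decomposition for each frequency box, as Demeter and Di Plinio \cite{DD} do for each forest.
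\end{abstract}
\maketitle

\section{Lacunary directions and their maximal operators}

\subsection{Lacunary sets} Following \cite{SS}, we call $\Omega\subset\R$ \emph{lacunary of order} $D$ if it is contained in the last member of a chain of closed sets $\Omega_0\subset\dots\subset\Omega_D$, where $\Omega_0$ is a single point and, for some $c>0$,
\begin{equation}\label{lac}
|\theta-\theta'|\geq c\,\dist(\theta,\Omega_{d-1})\qquad\text{for all distinct }\theta,\theta'\in\Omega_d,\quad 1\le d\le D.
\end{equation}
Such sets are countable. A positive sequence with $\theta_{j+1}\le\varrho\theta_j$, where $\varrho<1$, has order one. The model set of order $D$, with $c=\frac12$, is
$$
\Omega_D^*=\{0\}\cup\big\{2^{-j_1}+\dots+2^{-j_d}:\ 1\le d\le D,\ 0<j_1<\dots<j_d\big\}.
$$

\subsection{The maximal operators} For $\Omega\subset\R$ and $z\in\R^2$, let
$$
\M_\Omega f(z)=\sup_{\theta\in\Omega}\ \sup_{r,h>0}\frac1{4rh}\int_{|x|\le r,\ |y-\theta x|\le h}|f(z+(x,y))|\,\d x\,\d y.
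$$
A rectangle whose longer side has slope in $[-1,1]$ is comparable to one of these parallelograms, and lacunarity is preserved by bi-Lipschitz maps. So, after finitely many rotations, estimates for $\M_\Omega$ cover all rectangles with a side in a bounded lacunary set of angles.

For a countable set $V\subset\R^n\setminus\{0\}$, the maximal operator over segments is
$$
\N_Vf(z)=\sup_{v\in V}\ \sup_{r>0}\frac1{2r}\int_{-r}^r|f(z-sv)|\,\d s.
$$
If $V=\{1\}\times\Omega$, Lebesgue's differentiation theorem gives $\N_Vf\lesssim\M_\Omega f$ almost everywhere. In $\R^n$, $n\geq2$, we consider the directions of Nagel, Stein and Wainger,
\begin{equation}\label{nsw}
V=\big\{v_j=(\theta_j^{a_1},\dots,\theta_j^{a_n}):j\geq1\big\},\qquad 0<\theta_{j+1}\le\varrho\theta_j,
\end{equation}
where $\varrho<1$ and $a_1<\dots<a_n$. We say that an operator $T$ is of \emph{weak type} $L(\log L)^a$ if
\begin{equation}\label{weak}
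\big|\{|Tf|>\lambda\}\big|\lesssim\int\frac{|f|}{\lambda}\log^a\Big(\e+\frac{|f|}\lambda\Big)\qquad\text{for all }f\text{ and }\lambda>0.
\end{equation}

\subsection{Earlier work} When $\Omega$ is a point, $\M_\Omega$ is the strong maximal function up to a shear. It is of weak type $L\log L$ \cite{JMZ,CF75}.

For the slopes $2^{-j}$, covering arguments of Str\"omberg \cite{St} and of C\'ordoba and Fefferman \cite{CF77} reach down to $p=2$. Nagel, Stein and Wainger \cite{NSW} used the Fourier transform to obtain all $p>1$, both in the plane and for the directions \eqref{nsw}. Sj\"ogren and Sj\"olin \cite{SS} treated sets of finite order; see also \cite{Al}. Carbery \cite{Ca} and Parcet and Rogers \cite{PR} found larger admissible sets in $\R^n$. For the converse question of which planar sets give bounded operators, see \cite{Ba,KLP}.

The arguments for $p<2$ bootstrap a vector-valued inequality, and they lose several powers of $p'$ on the way. By extrapolation they can give \eqref{weak} with some large $a$. Negative results near $L^1$ for rotated rectangles can be found in \cite{Mo}. To our knowledge the optimal class has not been determined, even for the slopes $2^{-j}$. The purpose of this paper is to determine it.

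\section{Main results}

Implicit constants may depend on $n$, $D$ and the constants in \eqref{lac} and \eqref{nsw}. Our first theorem settles the planar problem in every order.

\begin{theorem}\label{thm1}
If $\Omega$ is lacunary of order $D$, then $\M_\Omega$ is of weak type $L(\log L)^{D+1}$. For $\Omega=\Omega_D^*$ and $f=\one_{[-1,1]^2}$, the two sides of \eqref{weak} with $a=D+1$ are comparable for all small $\lambda$.
\end{theorem}

By the usual density argument, the corresponding rectangles differentiate the integral of every function that is locally in $L(\log L)^{D+1}$. The growth of the $L^p$ norms also follows.

\begin{corollary}\label{cor}
If $\Omega$ is lacunary of order $D$ and $1<p\le2$, then
$$
\|\M_\Omega\|_{L^p\to L^{p,\infty}}\lesssim(p')^{D+1},\qquad\|\M_\Omega\|_{L^p\to L^p}\lesssim(p')^{D+2}.
$$
Both bounds are attained, up to constants, by $\Omega_D^*$.
\end{corollary}

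\begin{proof}[Proof that Theorem \ref{thm1} implies Corollary \ref{cor}]
Applying the theorem to $f\one_{|f|>\lambda/2}$, we may restrict the integral in \eqref{weak} to $\{|f|>\lambda/2\}$. The upper bounds then follow from
$$
\sup_{s>1/2}s^{1-p}\log^{D+1}(\e+s)\lesssim(p')^{D+1},\qquad\int_{1/2}^\infty\frac{\log^{D+1}(\e+s)}{s^p}\,\d s\lesssim(p')^{D+2},
$$
since $(p')^{1/p}\sim p'$. Both quantities are in fact comparable to these powers of $p'$, so testing on $\one_{[-1,1]^2}$ gives the lower bounds.
\end{proof}

The strong maximal function in $\R^n$ needs $L(\log L)^{n-1}$, and it enters the known proofs of the $L^p$ bounds. The endpoint for the directions \eqref{nsw}, however, does not depend on $n$.

\begin{theorem}\label{thm2}
For every $n\geq2$ and every $V$ as in \eqref{nsw}, the operator $\N_V$ is of weak type $L(\log L)^2$.
\end{theorem}

A single direction of segments gives weak type $(1,1)$, so one might expect segments to save a logarithm over rectangles. They do not.

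\begin{theorem}\label{thm3}
Let $D\geq1$ and $V=\{1\}\times\Omega^*_D$, or let $D=1$ and $V$ be as in \eqref{nsw} with $\theta_j=\varrho^j$. For every large $m$ there are $f\ne0$ and $\lambda>0$ with
$$
\|f\|_\infty\le m^{Cm}\lambda,\qquad\big|\{\N_Vf>\lambda\}\big|\gtrsim m^{D+1}\frac{\|f\|_1}\lambda.
$$
Hence $\N_V$ is not of weak type $L(\log L)^a$ for any $a<D+1$.
\end{theorem}

The lower bounds are proved in Section \ref{seclow}. The upper bounds come from three propositions, for which we need some notation. Put
$$
\Phi_m(s)=\frac{s^2}{1+s}\log^m(\e+s),\qquad\text{so that}\qquad 2\Phi_m(s)\le\Phi_m(2s)\lesssim\Phi_m(s).
$$
An operator $T$ is of \emph{type} $\Phi_m$ if $|\{Tf>1\}|\lesssim\int\Phi_m(f)$ for all nonnegative $f\in C_c^\infty$. For a maximal operator over sets of positive measure, this implies weak type $L(\log L)^m$, by homogeneity, Fatou's lemma and monotone convergence.

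Write $z=(z_1,z')\in\R\times\R^{n-1}$ and $R(L,w)=[-L,L]\times[-w,w]^{n-1}$. For a countable family $\A$ of invertible matrices, define
$$
\M_\A f(z)=\sup_{A\in\A}\ \sup_{0<w\le L}\frac1{|AR(L,w)|}\int_{z+AR(L,w)}|f|.
$$
Let $\M^0_\A$ be the same supremum restricted to $w=L$. For a matrix $A$ and a symbol $\mu$, set
$$
\widehat{T_{A,\mu}f}(\xi)=\mu(A^{\top}\xi)\widehat f(\xi),\qquad\kappa_A(z)=|\det A|^{-1}(1+|A^{-1}z|)^{-2n}.
$$
We say that $\A$ has \emph{entropy of order} $m$ if there is $\gamma>0$ with the following property. For every smooth $\mu$ supported in
$$
\Sigma_\gamma=\{\zeta:\ |\zeta_1|\le\gamma,\ \tfrac12\le|\zeta'|\le2\}
$$
and every nonnegative $f\in C_c^\infty$,
\begin{equation}\label{ent}
\sum_{A\in\A}\sum_{t\in2^\Z}\int\frac{|T_{tA,\mu}f|^2}{1+\kappa_{tA}*f}\lesssim_\mu\int\Phi_m(f).
\end{equation}

\begin{proposition}\label{mainprop}
If $\A$ has entropy of order $m$ and $\M^0_\A$ is of type $\Phi_m$, then $\M_\A$ is of type $\Phi_m$.
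\end{proposition}

We apply this to two families. Given the chain in \eqref{lac} with $D\ge1$, and $\theta\in\Omega_D\setminus\Omega_{D-1}$, put $\sigma=\dist(\theta,\Omega_{D-1})$ and define $A_\theta$ by
\begin{equation}\label{Atheta}
A_\theta e_1=\sigma^{-1}(1,\theta),\qquad A_\theta e_2=(0,1).
\end{equation}
For the directions \eqref{nsw}, fix an orthogonal matrix $O$ with $Oe_1=n^{-1/2}(1,\dots,1)$ and put
\begin{equation}\label{Aj}
A_j={\rm diag}(v_j)\,O.
\end{equation}

\begin{proposition}\label{entprop}
The family \eqref{Atheta} has entropy of order $D+1$. The family \eqref{Aj} has entropy of order $2$.
\end{proposition}

Finally, let $\M_\square$ be the centered maximal operator over the axis-parallel boxes with half-sides $2^{-b-a_l\tau}$, $1\le l\le n$, where $b,\tau\in\R$.

\begin{proposition}\label{boxprop}
The operator $\M_\square$ is of type $\Phi_2$.
\end{proposition}

\begin{proof}[Proof that the propositions imply Theorem \ref{thm2} and the upper bound in Theorem \ref{thm1}]
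We show by induction that $\M_{\Omega_D}$ is of type $\Phi_{D+1}$. For $D=0$, apply the strong maximal theorem to $f\one_{f>1/2}$. For $D\geq1$, let $\A$ be the family \eqref{Atheta}, and consider a parallelogram with slope $\theta\in\Omega_D\setminus\Omega_{D-1}$ and parameters $r,h$. If $h\le\sigma r$, it equals $A_\theta R(\sigma r,h)$. If $h\geq\sigma r$, it lies in the parallelogram with parameters $r,2h$ whose slope is a point of $\Omega_{D-1}$ nearest to $\theta$. Therefore
$$
\M_{\Omega_D}\le\max\{\M_\A,2\M_{\Omega_{D-1}}\},\qquad\M^0_\A\le2\M_{\Omega_{D-1}},
$$
and Propositions \ref{mainprop} and \ref{entprop} complete the induction.

For the family \eqref{Aj} we have $\M^0_\A\lesssim\M_\square$, so $\M_\A$ is of type $\Phi_2$. Since $A_je_1$ is parallel to $v_j$, letting $w\to0$ gives $\N_Vf\lesssim\M_\A f$ almost everywhere.
\end{proof}

\begin{remark}
One step of the proof parallels the scheme of Demeter and Di Plinio \cite[Section 5]{DD}, which builds on \cite{NOT,OT}. They remove one exceptional set and then choose a new good function for each forest. That function has the same wave packet coefficients as $f$ on the forest, and its $L^2$ norm grows with the number of frequencies present. Only $L^2$ estimates are used afterwards.

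Lemma \ref{CZ} likewise chooses a good function for each direction and each frequency box, by a classical Calder\'on-Zygmund decomposition along lines. Here infinitely many boxes lie above every point, so counting them is useless. The count is replaced by \eqref{ent}, which charges one logarithm for each parameter needed to locate a box.

Several other ingredients are borrowed. The splitting of an average into a fatter average and a part with frequencies in a cone is from \cite{NSW}. Heat flow along a convex function is a standard Bellman function technique; see \cite{PV}. Discarding the Littlewood-Paley pieces that sit where $f$ has large averages goes back to the product good-$\lambda$ arguments of \cite{GS,Me}.
\end{remark}

\section{Combinatorics of frequency boxes}

\subsection{Families of finite depth} Consider a countable indexed family of pairs $(A_s,\mu_s)$, where $A_s$ is an invertible matrix and $\mu_s$ is a symbol. We say that it has \emph{depth} $m$ if there are a constant $B$ and nonzero vectors $\nu_1(s),\dots,\nu_m(s)\in\R^n$ with the following properties.
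\begin{itemize}
\item[(i)] Each tuple $(\nu_1,\dots,\nu_m)$ comes from at most $B$ indices $s$. For each $d$, once $\nu_1,\dots,\nu_{d-1}$ are prescribed, $\nu_d$ lies in a union of at most $B$ sets of the form $\{2^k\nu:k\in\Z\}$.
\item[(ii)] The vectors $u_d=A_s^{-1}\nu_d(s)$ satisfy $|u_d|\le B$, and the functions $\mu_s(\zeta)/\prod_{d}(u_d\cdot\zeta)$ form a bounded subset of $C_c^\infty(\R^n)$.
\end{itemize}

\begin{lemma}\label{depth1}
If $\mu$ is smooth and supported in $\Sigma_{1/8}$, then the pairs $(tA_\theta,\mu)$, with $\theta\in\Omega_D\setminus\Omega_{D-1}$ and $t\in2^\Z$, have depth $D+1$.
\end{lemma}

\begin{proof}
Fix $\theta$ and let $\sigma_d=\dist(\theta,\Omega_d)$. Let $\rho_0$ be the point of $\Omega_0$. For $1\le d\le D$, let $\rho_d$ be a point of $\Omega_d$ nearest to $\theta$ if $\sigma_d<\sigma_{d-1}/2$, and let $\rho_d=\rho_{d-1}$ otherwise. Then $\rho_D=\theta$, and by induction $r_d=|\theta-\rho_d|$ satisfies $\sigma_d\le r_d\le2^d\sigma_d$. For $d<D$ choose $k_d\in\Z$ with $1\le2^{k_d}r_d<2$.

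If $\rho_d\neq\rho_{d-1}$, then
$$
\dist(\rho_d,\Omega_{d-1})\geq\sigma_{d-1}/2\geq2^{-d}r_{d-1},\qquad|\rho_d-\rho_{d-1}|\le2r_{d-1}.
$$
By \eqref{lac}, the pair $(\rho_{d-1},k_{d-1})$ thus leaves $O(1)$ possibilities for $\rho_d$. This proves (i) for the vectors
$$
\nu_1=(0,t),\qquad\nu_{d+2}=t\,2^{k_d}(1,\rho_d),\quad0\le d<D.
$$
With $\sigma=\sigma_{D-1}$, we have $u_1=e_2$ and $u_{d+2}=2^{k_d}(\sigma,\rho_d-\theta)$. The first coordinate of $u_{d+2}$ is at most $2$, because $\sigma\le r_d$. The second has modulus in $[1,2)$. So all the forms $u_d\cdot\zeta$ have modulus at least $\frac14$ on $\Sigma_{1/8}$, which gives (ii).
\end{proof}

\begin{lemma}\label{depth2}
If $\gamma$ is small, every smooth $\mu$ supported in $\Sigma_\gamma$ is a finite sum of symbols $\mu'$ for which the pairs $(tA_j,\mu')$, with $j\geq1$ and $t\in2^\Z$, have depth $2$.
\end{lemma}

\begin{proof}
For $\zeta\in\Sigma_\gamma$, the vector $O\zeta$ has length at least $\frac12$, and the sum of its coordinates is $\sqrt n\,\zeta_1$. If $\gamma$ is small, two of its coordinates therefore have modulus $\gtrsim1$. By a partition of unity we may assume that these are the coordinates $i\neq i'$ throughout the support of $\mu'$.

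Take $\nu_1=2^ke_i$ and $\nu_2=2^{k'}e_{i'}$, where $2^k\sim t\theta_j^{a_i}$ and $2^{k'}\sim t\theta_j^{a_{i'}}$. Then $u_1\cdot\zeta$ and $u_2\cdot\zeta$ are comparable to $(O\zeta)_i$ and $(O\zeta)_{i'}$, which gives (ii). The sequence $\theta_j^{a_i-a_{i'}}$ is lacunary, so $(k,k')$ determines $(j,t)$ up to $O(1)$ choices. This gives (i).
\end{proof}

\subsection{Corners} The next identity will reduce $\M_\square$ to two parameters. For $k\in\Z^n$, let
$$
\ell_l(\tau)=k_l-a_l\tau,\qquad h(\tau)=\max_l\ell_l(\tau).
$$
For $i'<i$, let $\mathcal K_{i,i'}$ be the set of $k$ for which the convex function $h$ has a corner with left slope $-a_i$ and right slope $-a_{i'}$.

Given $k_i$ and $k_{i'}$, define $b^*,\tau^*$ by $k_l=b^*+a_l\tau^*$ for $l=i,i'$. Then $k\in\mathcal K_{i,i'}$ exactly when $k_l\le b^*+a_l\tau^*$ for all other $l$, with strict inequality if $l<i'$ or $l>i$. In other words,
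\begin{equation}\label{corner}
k\in\mathcal K_{i,i'}\iff k_l\le k_l^*\quad\text{for all }l\neq i,i',
\end{equation}
where the integers $k_l^*$ depend only on $k_i,k_{i'}$ and satisfy $|k_l^*-b^*-a_l\tau^*|\le1$.

\begin{lemma}\label{cornerlem}
Let $b,\tau\in\R$ and $\beta_l=b+a_l\tau$. For all $k\in\Z^n$,
$$
\prod_{l=1}^n\one_{k_l\le\beta_l}=\one_{k_n\le\beta_n}-\sum_{i'<i}\one_{\mathcal K_{i,i'}}(k)\,\one_{k_i\le\beta_i}\,\one_{k_{i'}>\beta_{i'}}.
$$
\end{lemma}

\begin{proof}
The left side is $\one_{h(\tau)\le b}$. The first term on the right is $\one_{\ell_n(\tau)\le b}$, and each corner contributes the indicator of $\ell_i(\tau)\le b<\ell_{i'}(\tau)$. This range is empty for a corner to the right of $\tau$. Since $h=\ell_n$ near $-\infty$, the ranges of the other corners partition $[\ell_n(\tau),h(\tau))$.
\end{proof}

\section{Entropy and partial sum estimates}

Fix $m\geq1$, put $a=\e^{2m+2}$, and let
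$$
\omega_d(W)=\frac{\log^d(a+W)}{a+W},\qquad W\geq0,\quad0\le d\le m.
$$
For $\nu\in\R^n$, let $G_\nu F(z)=(2\pi)^{-1/2}\int F(z-r\nu)\,\e^{-r^2/2}\,\d r$ and $D_\nu=(\nu\cdot\nabla)G_\nu$. The symbol of $D_\nu$ is $2\pi i(\nu\cdot\xi)\,\e^{-2\pi^2(\nu\cdot\xi)^2}$. The following lemma says that each parameter costs one logarithm.

\begin{lemma}\label{heat}
Let $F\in L^2$ be real, let $W\geq0$ be bounded, and let $1\le d\le m$. Then
$$
\int_0^\infty\!\!\int|D_{s\nu}F|^2\,\omega_{d-1}(G_{s\nu}W)\,\d z\,\frac{\d s}s\le4\int F^2\,\omega_d(W)\,\d z.
$$
\end{lemma}

\begin{proof}
Put $g=1/\omega_d$ and $\Lambda=\log(a+W)\geq2(d+1)$. Differentiation gives
$$
0<g'\le\Lambda^{-d},\qquad g''=-\frac{d\,\Lambda^{-d-1}}{a+W}\Big(1-\frac{d+1}\Lambda\Big),
$$
so that $-gg''\geq(g')^2/(2\Lambda)$. Let $\mathcal B(F,W)=F^2/g(W)$. For a vector $(p,q)$, put $r=Fg'q/g$. The Hessian of $\mathcal B$ at $(p,q)$ equals
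$$
\frac2g(p-r)^2-\frac{g''}{(g')^2}\,r^2\geq\frac1g\Big(2(p-r)^2+\frac{r^2}{2\Lambda}\Big)\geq\frac{p^2}{4g\Lambda}=\frac{p^2}4\,\omega_{d-1}(W).
$$
In particular $\mathcal B$ is convex.

The functions $F_\tau=G_{\sqrt\tau\nu}F$ and $W_\tau=G_{\sqrt\tau\nu}W$ solve $\partial_\tau=\frac12(\nu\cdot\nabla)^2$. Integrating by parts along lines parallel to $\nu$, we get
$$
-\frac{\d}{\d\tau}\int\mathcal B(F_\tau,W_\tau)\geq\frac18\int|\nu\cdot\nabla F_\tau|^2\,\omega_{d-1}(W_\tau),\qquad\tau>0.
$$
By Jensen's inequality, $0\le\int\mathcal B(F_\tau,W_\tau)\le\int\mathcal B(F,W)$. Integrate in $\tau$ and substitute $\tau=s^2$.
\end{proof}

\begin{lemma}\label{entlem}
If the family $(A_s,\mu_s)$ has depth $m$, then for nonnegative $f\in C_c^\infty$,
$$
\sum_s\int\frac{|T_{A_s,\mu_s}f|^2}{1+\kappa_{A_s}*f}\lesssim\int\Phi_m(f).
$$
\end{lemma}

\begin{proof}
For $r\in[1,2]^m$ and $\nu_d=\nu_d(s)$, put
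$$
F_{s,r}=D_{r_m\nu_m}\cdots D_{r_1\nu_1}f,\qquad W_{s,r}=G_{r_m\nu_m}\cdots G_{r_1\nu_1}f.
$$
Fix $\nu_1,\dots,\nu_{m-1}$ and $r_1,\dots,r_{m-1}$. By (i), the sum over $\nu_m$ and the integral in $r_m$ are dominated by at most $B$ integrals of the kind in Lemma \ref{heat}. That lemma removes the last pair of operators and replaces $\omega_0$ by $\omega_1$. After $m$ such steps,
\begin{equation}\label{iter}
\sum_s\int_{[1,2]^m}\int|F_{s,r}|^2\,\omega_0(W_{s,r})\,\d z\,\d r\lesssim\int f^2\,\omega_m(f)\lesssim\int\Phi_m(f).
\end{equation}

We have $\nu_d\cdot\xi=u_d\cdot A_s^\top\xi$. By (ii), the quotient of $\mu_s$ by the product of the symbols of the $D_{r_d\nu_d}$ stays, in the variable $A_s^\top\xi$, in a bounded subset of $C_c^\infty$. Hence $|T_{A_s,\mu_s}f|\lesssim\kappa_{A_s}*|F_{s,r}|$. Since the $u_d$ are bounded, we also have $\kappa_{A_s}*W_{s,r}\lesssim\kappa_{A_s}*f$. The Cauchy-Schwarz inequality now gives
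$$
|T_{A_s,\mu_s}f|^2\lesssim(1+\kappa_{A_s}*f)\cdot\kappa_{A_s}*\big(|F_{s,r}|^2\,\omega_0(W_{s,r})\big).
$$
Divide by the first factor, integrate in $z$ and $r$, and use \eqref{iter}.
\end{proof}

Proposition \ref{entprop} follows from Lemmas \ref{depth1}, \ref{depth2} and \ref{entlem}. The only other estimate we need is a standard one in $L^2$. A subscript $t$ on a kernel denotes its $L^1$ normalized dilate to scale $t$.

\begin{lemma}\label{partial}
Let $\psi$ be a smooth, compactly supported kernel of mean zero, acting in some of the coordinates of $\R^n$. Then
$$
\Big\|\sup_J\Big|\sum_{t\in J}\psi_t*g_t\Big|\Big\|_2^2\lesssim\sum_t\|g_t\|_2^2,
$$
where $J$ runs over the finite intervals of $2^\Z$. If $\psi'$ is another such kernel, acting in a disjoint set of coordinates, then
$$
\Big\|\sup_{J,J'}\Big|\sum_{t\in J,\,t'\in J'}\psi_t*\psi'_{t'}*g_{t,t'}\Big|\Big\|_2^2\lesssim\sum_{t,t'}\|g_{t,t'}\|_2^2.
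$$
\end{lemma}

\begin{proof}
We may assume that finitely many of the $g$'s are nonzero and, by taking differences, that $J=\{t\geq w\}$. Let $\phi$ be a bump function of integral one in the coordinates of $\psi$, and write
$$
\one_{t\geq w}\,\psi_t=\phi_w*\psi_t+e_{w,t}.
$$
Then $|\widehat{e_{w,t}}|\lesssim\min(t/w,w/t)$ and $\sum_t|\widehat{\psi_t}|\lesssim1$. The first term contributes at most a Hardy-Littlewood maximal function of $\sum_t\psi_t*g_t$, and this sum is estimated by Plancherel's theorem. For the second term, replace the supremum in $w$ by an $\ell^2$ sum, and use Plancherel's theorem and Schur's test.

With two kernels, split both in this way. In each of the four resulting terms, use a maximal function for every factor $\phi$ and an $\ell^2$ sum for every factor $e$.
\end{proof}

\section{Proofs of Propositions \ref{mainprop} and \ref{boxprop}}

Throughout this section $f\in C_c^\infty$ is nonnegative. We begin with Proposition \ref{mainprop}, and abbreviate $\M=\M_\A$ and $\M^0=\M^0_\A$.

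\subsection{Reductions} It is enough to find $c_1>0$ such that
\begin{equation}\label{goodlambda}
|G|\lesssim\int\Phi_m(f),\qquad G=\{1<\M f\le2,\ \M^0f\le c_1\}.
\end{equation}
Indeed, the hypothesis on $\M^0$ then gives $|\{1<\M f\le2\}|\lesssim\int\Phi_m(f)$. We apply this to $2^{-k}f$ for $k\geq0$, and sum using $\Phi_m(2^{-k}s)\le2^{-k}\Phi_m(s)$.

Whenever a matrix $A\in\A$ is fixed, we work in the coordinates in which it is the identity. The change of variables multiplies all integrals by the same factor. In these coordinates the kernels
$$
\kappa_{L,w}(z)=\frac1{Lw^{n-1}}\Big(1+\frac{|z_1|}L+\frac{|z'|}w\Big)^{-2n},\qquad w\le L,
$$
satisfy $\kappa_{L,w}*f\lesssim\M f$ and $\kappa_{L,L}*f\lesssim\M^0f$.

We fix five kernels. In the variable $z_1$:
\begin{itemize}
\item[$\cdot$] $\alpha(z_1)=(1-|z_1|)_+$;
\item[$\cdot$] $\chi$ is a Schwartz function, with $\widehat\chi$ supported in $[-\gamma,\gamma]$ and equal to $1$ near $0$.
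\end{itemize}
In the variable $z'$:
\begin{itemize}
\item[$\cdot$] $p\in C_c^\infty$ is nonnegative, with $p\geq1$ on $[-1,1]^{n-1}$;
\item[$\cdot$] $\varphi$ is a Schwartz function, with $\widehat\varphi=1$ for $|\zeta'|\le1$ and $\widehat\varphi=0$ for $|\zeta'|\geq2$;
\item[$\cdot$] $\psi\in C_c^\infty$ has mean zero, and $\widehat\psi\neq0$ for $\frac12\le|\zeta'|\le2$.
\end{itemize}
For $\psi$ one can take the Laplacian of a narrow bump function. Put $q=\varphi-\varphi_2$ and
$$
\mu(\zeta)=\widehat\chi(\zeta_1)\,\frac{\widehat q(\zeta')}{\widehat\psi(\zeta')},\qquad F_{A,t}=T_{tA,\mu}f,\qquad W_{A,t}=\kappa_{tA}*f.
$$
The symbol $\mu$ is supported in $\Sigma_\gamma$, so \eqref{ent} applies to it. In the coordinates of $A$ we have $\psi_t*F_{A,t}=\chi_t*q_t*f$.

\subsection{Negligible terms} Let $z\in G$. Since $\M f(z)>1$, there are $A\in\A$ and $w\le L$ in $2^\Z$ such that
$$
\alpha_L*p_w*f(z)\geq c_0,
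$$
where $c_0>0$ depends only on $n$. For a small $\eps\in2^\Z$, write
$$
p_w=(p_w-p_w*\varphi_{\eps w})+p_w*\varphi_{\eps L}+\sum_{\eps w\le t<\eps L}p_w*q_t.
$$
After multiplication by $\alpha_L(z_1)$, the first term is $O(\eps\kappa_{L,w})$ and the second is $O_\eps(\kappa_{L,L})$.

In the remaining sum we replace $\alpha_L$ by $\alpha_L*\chi_t$. Define $K$ by $\widehat K(\tau)=(1-\widehat\chi(\tau))/(2\pi i\tau)^2$. This function is bounded and rapidly decreasing, and
$$
\alpha_L-\alpha_L*\chi_t=t^2\,\alpha_L''*K_t=\frac{t^2}{L^2}\big(K_t(\cdot+L)-2K_t+K_t(\cdot-L)\big).
$$
The right side is $O\big(tL^{-2}(1+|z_1|/L)^{-2n}\big)$. So the replacement changes the $t$-th kernel by $O\big(\frac tL\,\kappa_{L,\max(t,w)}\big)$, and these errors add up to $O(\eps\M f(z))$.

Altogether, the terms we have discarded contribute at most $C\eps\M f(z)+C_\eps\M^0f(z)$. We fix first $\eps$ and then $c_1$ so that this is at most $c_0/2$ on $G$. Thus for every $z\in G$ there are $A,L,w$ with
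\begin{equation}\label{large}
\Big|\sum_{\eps w\le t<\eps L}\alpha_L*p_w*\psi_t*F_{A,t}(z)\Big|\geq\frac{c_0}2.
\end{equation}

\subsection{A Calder\'on-Zygmund decomposition for each frequency box} Let $\D$ be a translate of the dyadic grid on $\R$. Let $\E_L$ be the conditional expectation, in the variable $z_1$, with respect to the intervals of $\D$ of length $L$. It commutes with convolutions in $z'$. The exceptional set in the next lemma is $\{\M f>2\}$, and it is the same for all boxes.

\begin{lemma}\label{CZ}
There are functions $g_{A,t}$, depending on $\D$, such that
\begin{equation}\label{gl2}
\sum_{A\in\A}\sum_{t\in2^\Z}\|g_{A,t}\|_2^2\lesssim\int\Phi_m(f),
\end{equation}
and such that, if $\M f(z)\le2$ and $\eps w\le t<\eps L$, then in the coordinates of $A$
\begin{equation}\label{same}
p_w*\psi_t*\E_LF_{A,t}(z)=p_w*\psi_t*\E_Lg_{A,t}(z).
\end{equation}
\end{lemma}

\begin{proof}
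Fix $A$ and $t$, and write $F=F_{A,t}$ and $W=W_{A,t}$. Let $\Lambda$ be a large constant. The function $W$ is integrable on every line $\R\times\{y'\}$. On each such line, select the maximal intervals of $\D$ on which the average of $W$ exceeds $\Lambda$. Let $g=g_{A,t}$ equal the average of $F$ on each selected interval, and equal $F$ elsewhere.

Off the selected intervals, $W\le\Lambda$. On a selected interval $I$, the average of $W$ is at most $2\Lambda$, so
$$
\int_I|g|^2=\frac1{|I|}\Big|\int_IF\Big|^2\le\frac1{|I|}\int_I(1+W)\cdot\int_I\frac{|F|^2}{1+W}\le(1+2\Lambda)\int_I\frac{|F|^2}{1+W}.
$$
Therefore $\|g\|_2^2\le(1+2\Lambda)\int|F|^2/(1+W)$, and \eqref{gl2} follows from \eqref{ent}.

To prove \eqref{same}, note that $p_w*\psi_t$ is supported in a ball of radius $Ct/\eps$. Let $|y'-z'|\le Ct/\eps$, and let $I\in\D$ contain $z_1$ and have length at least $L$. The kernel defining $W$ is at most a constant times $\sum_{k\geq0}2^{-kn}$ times the normalized indicator of $R(2^kt,2^kt)$. Since $t\le|I|$, the average of $W$ over $I\times\{y'\}$ is at most a constant, depending on $\eps$, times
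$$
\sum_{k\geq0}2^{-kn}\cdot\Big(\text{the average of $f$ over }z+R\big(C2^k|I|/\eps,\,C2^kt/\eps\big)\Big)\lesssim\M f(z)\le2.
$$
We choose $\Lambda$ larger than this bound, so that no such $I$ is selected on the line through $y'$.

It follows that every selected interval on this line is either contained in, or disjoint from, the interval of length $L$ that contains $z_1$. Hence $\E_LF(z_1,y')=\E_Lg(z_1,y')$, which proves \eqref{same}.
\end{proof}

\subsection{Proof of \eqref{goodlambda}} Fix $L_0\in2^\Z$. Let $Z_A(z)$ be the supremum of the left side of \eqref{large} over $w\le L\le L_0$. Translate the dyadic grid by a random amount, uniformly distributed in $[0,L_0)$, and denote expectation by $\mathbb E$. For $L\le L_0$, the operator $\mathbb E\,\E_L$ is convolution with $\alpha_L$.

By \eqref{same}, on the set $\{\M f\le2\}$ we have
$$
Z_A\lesssim\mathbb E\,M_1M'\Big(\sup_J\Big|\sum_{t\in J}\psi_t*g_{A,t}\Big|\Big),
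$$
where $M_1$ and $M'$ are the Hardy-Littlewood maximal operators in $z_1$ and $z'$. Their $L^2$ bounds, Lemma \ref{partial} and \eqref{gl2} give
$$
\sum_{A\in\A}\int_{\{\M f\le2\}}Z_A^2\lesssim\mathbb E\sum_{A,t}\|g_{A,t}\|_2^2\lesssim\int\Phi_m(f).
$$
Let $L_0\to\infty$. By \eqref{large}, the limit of $\sum_AZ_A^2$ is at least $c_0^2/4$ on $G$. This proves \eqref{goodlambda}, and with it Proposition \ref{mainprop}.

\subsection{Proof of Proposition \ref{boxprop}} As before, it suffices to bound the measure of $G=\{1<\M_\square f\le2\}$ by a multiple of $\int\Phi_2(f)$.

Let $\phi\geq0$ be an even Schwartz function on $\R$, with $\int\phi=1$, $\phi(0)>0$ and $\widehat\phi$ supported in $[-1,1]$. Let $P^l_k$ be convolution with $\phi_{2^{-k}}$ in the $l$-th variable, and put $\Delta^l_k=P^l_k-P^l_{k-1}$. The symbol of $\Delta^l_k$ is $\delta(2^{-k}\xi_l)$, where $\delta(\xi)=\widehat\phi(\xi)-\widehat\phi(2\xi)$ vanishes to second order at $0$.

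For $z\in G$ there are $b,\tau$ such that, with $\beta_l=b+a_l\tau$,
$$
\prod_lP^l_{\lfloor\beta_l\rfloor}f(z)\gtrsim1.
$$
Multiply the identity of Lemma \ref{cornerlem} by $\prod_l\Delta^l_{k_l}f$ and sum over $k\in\Z^n$. The series converges absolutely, since $\widehat f\in L^1$ and $\sum_k|\delta(2^{-k}\xi)|\lesssim1$. By \eqref{corner}, the result is
\begin{equation}\label{expand}
\prod_lP^l_{\lfloor\beta_l\rfloor}f=P^n_{\lfloor\beta_n\rfloor}f-\sum_{i'<i}\ \sum_{k_i\le\beta_i,\ k_{i'}>\beta_{i'}}\Delta^i_{k_i}\Delta^{i'}_{k_{i'}}\prod_{l\neq i,i'}P^l_{k_l^*}f.
\end{equation}
The first term is dominated by a one-dimensional maximal function. It exceeds a given constant on a set of measure $\lesssim\int\Phi_0(f)$, by the weak $(1,1)$ inequality applied to the large values of $f$.

Now fix $i'<i$, and write $s=(k_i,k_{i'})$. Let $\psi\in C_c^\infty([-1,1])$ be the derivative of a narrow bump function, so that $\widehat\psi(\xi)/\xi\neq0$ on $[-1,1]$. Then $\delta(\xi)/\widehat\psi(\xi)$ is $\xi$ times a function in $C_c^\infty$. Put $k_i^*=k_i$, $k_{i'}^*=k_{i'}$, and
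$$
A_s={\rm diag}\big(2^{-k_l^*}\big),\qquad\mu(\zeta)=\frac{\delta(\zeta_i)\,\delta(\zeta_{i'})}{\widehat\psi(\zeta_i)\,\widehat\psi(\zeta_{i'})}\prod_{l\neq i,i'}\widehat\phi(\zeta_l).
$$
The term of \eqref{expand} with index $s$ is $\Psi_s*F_s$. Here $F_s=T_{A_s,\mu}f$, and $\Psi_s$ is the product of $\psi_{2^{-k_i}}$ in the variable $z_i$ and $\psi_{2^{-k_{i'}}}$ in the variable $z_{i'}$. The pairs $(A_s,\mu)$ have depth $2$, with $\nu_1=2^{-k_i}e_i$ and $\nu_2=2^{-k_{i'}}e_{i'}$.

The box $A_s[-1,1]^n$ is comparable to one of those defining $\M_\square$. So there is a constant $\Lambda$ such that $\kappa_{A_s}*f\le\Lambda$ on $z+A_s[-1,1]^n$ for all $z\in G$. Define
$$
g_s=F_s\,\one_{\{\kappa_{A_s}*f\le\Lambda\}}.
$$
Then $\Psi_s*F_s=\Psi_s*g_s$ on $G$, and Lemma \ref{entlem} gives $\sum_s\|g_s\|_2^2\lesssim\int\Phi_2(f)$.

The inner sum in \eqref{expand} runs over a product of two intervals. By Lemma \ref{partial}, its supremum over $b,\tau$ has squared $L^2(G)$ norm $\lesssim\int\Phi_2(f)$. Chebyshev's inequality finishes the proof.

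\section{Lower bounds}\label{seclow}

\subsection{The square} We prove the second assertion of Theorem \ref{thm1}. This example is elementary, and we do not claim it as new.

Let $N$ be large. Consider the slopes $\theta\in\Omega_D^*$ that are multiples of $2^{-\lfloor N/4\rfloor}$, and the integers $l\in[3N/4,N]$. There are $\gtrsim N^{D+1}$ pairs $(\theta,l)$. The sets
$$
\{(x,y):\ 2^{l-1}\le x<2^l,\ |y-\theta x|\le2^{N-l}\}
$$
have measure $2^N$. They are pairwise disjoint, because $2^{l-1-N/4}>2^{N-l+1}$. At each point of such a set, the parallelogram with slope $\theta$, $r=2^{l+1}$ and $h=3\cdot2^{N-l}$ contains $[-1,1]^2$. Hence $\M_{\Omega_D^*}\one_{[-1,1]^2}\geq2^{-N}/6$ on a set of measure $\gtrsim N^{D+1}2^N$, as required.

\subsection{Proof of Theorem \ref{thm3}} We use a Riesz product. Let $\varrho_1=\frac12$ in the first case and $\varrho_1=\varrho^{a_2-a_1}$ in the second. In both cases every sum of $D$ distinct positive integer powers of $\varrho_1$ is the slope, in the first two coordinates $(x,y)$, of a direction in $V$.

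Put $K=m\binom mD$, and let $B\geq4K$ be an integer power of $1/\varrho_1$. For $1\le a,b\le m$, let $p_a=B^a$ and $q_b=B^{(m+1)b}$. With the Fej\'er kernel $\mathcal F(s)=\sum_{|k|<K}(1-|k|/K)\,\e^{2\pi iks}$, define
$$
f_0(x,y)=\prod_{a=1}^m\mathcal F(p_ax)\prod_{b=1}^m\mathcal F(q_by).
$$
This trigonometric polynomial has mean $1$ and satisfies $0\le f_0\le K^{2m}$.

For $S\subset\{1,\dots,m\}$ with $D$ elements and $1\le b\le m$, put $p_S=\sum_{a\in S}p_a$ and $\theta=p_S/q_b$. This gives $K$ distinct admissible slopes. A frequency $(\sum_ak_ap_a,\sum_{b'}k'_{b'}q_{b'})$ of $f_0$ is orthogonal to $(1,\theta)$ exactly when
$$
\sum_{a,b'}\big(k_a\one_{b'=b}+k'_{b'}\one_{a\in S}\big)\,p_aq_{b'}=0.
$$
The products $p_aq_{b'}$ are distinct powers of $B$, and the coefficients are integers of modulus less than $2K$. So all the coefficients vanish, which means that $k'_{b'}=0$ for $b'\neq b$ and $k_a=-k'_b\one_{a\in S}$.

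Consequently, as $r\to\infty$, the averages of $f_0$ over segments of slope $\theta$ and half-length $r$ converge uniformly to
$$
\sum_{|k|<K}\Big(1-\frac{|k|}K\Big)^{D+1}\e^{2\pi ik(q_by-p_Sx)}.
$$
This sum is at least $2c_DK$ on the set $E_\theta$ where $\dist(q_by-p_Sx,\Z)\le1/(8K)$. Fix $r$ so large that the averages exceed $\lambda=c_DK$ on $E_\theta$, for every one of our slopes.

Each $E_\theta$ has density $1/(4K)$. The linear forms attached to two different slopes are independent, so $E_\theta\cap E_{\theta'}$ has density $1/(4K)^2$. The union of the $E_\theta$ therefore has density at least $\frac14-\frac1{32}$.

Finally let $f=f_0\one_Q$, where $Q$ is a sufficiently large cube in $\R^n$. Then $\|f\|_1\le2|Q|$ and $|\{\N_Vf>\lambda\}|\geq|Q|/8$. Since $\lambda\sim K\sim m^{D+1}$ and $\|f\|_\infty\le K^{2m}$, both inequalities of the theorem follow. If \eqref{weak} held, we would get $m^{D+1}\lesssim(m\log m)^a$ for all large $m$, and hence $a\geq D+1$.

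\section{Concluding remarks}

For rectangles, Theorem \ref{thm1} identifies the optimal Orlicz class. For segments we have identified only the optimal power of the logarithm. Theorem \ref{thm3} leaves room for a gain of at most $(\log\log L)^{D+1}$, and we do not know whether any gain is possible. Both examples also use the arithmetic structure of geometric sequences. Much sparser sets of slopes may have a better endpoint.

In higher dimensions, it would be interesting to find the endpoint for Carbery's directions $(2^{k_1},\dots,2^{k_n})$ and for the general sets of \cite{PR}. Proposition \ref{mainprop} holds for any family of matrices, but the proof of Lemma \ref{depth2} does not extend to these sets. When $n\geq3$, two side lengths of a frequency box no longer determine the direction.

\end{document}
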